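\documentclass[runningheads]{lipics-v2021}
\usepackage{amsmath,amssymb}

\newcommand{\Oh}{{\cal O}}
\newcommand{\tO}{\widetilde{\cal O}}
\newcommand{\T}{{\cal T}}
\newcommand{\St}{{\cal S}}

\nolinenumbers
\hideLIPIcs

\title{A Sublinear Solution for Dynamic Planar Graph Isomorphism}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}

\begin{document}
\maketitle

\begin{abstract}
We study how to maintain a planar graph under edge insertions and deletions, so as to tell at any time whether two of its connected components are isomorphic. This includes testing two changing planar graphs for isomorphism. The static problem takes linear time [Hopcroft and Wong, STOC 1974], and the dynamic one takes constant parallel time with polynomial work [Datta et al., 2026], but we know of no sequential solution faster than starting afresh after each update. We give one with $\Oh(n^{0.998})$ expected amortized update time and constant query time, for all planar graphs on $n$ vertices. Its answers are correct whp. The solution computes the Karp-Rabin fingerprint of a canonical traversal without performing the traversal. One update can change this traversal almost everywhere, yet it remains a concatenation of sublinearly many preprocessed strings.
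\end{abstract}

\section{Introduction}\label{sec:intro}

Suppose that a planar graph changes over time, one edge at a time, and that after each change we want to know which of its connected components are isomorphic. An update may join two large components or separate them. No root, embedding, or vertex correspondence is supplied. This is the {\em dynamic planar graph isomorphism} problem. On labeled paths it amounts to the dynamic strings problem, where strings are split, concatenated, and compared.

The static problem is classical. Weinberg~\cite{Wei66} encoded a rooted 3-connected planar graph by a canonical traversal, which gives a quadratic test when all roots are tried. Hopcroft and Tarjan~\cite{HT73a,HT73b} obtained $\Oh(n\log n)$ time, and Hopcroft and Wong~\cite{HW74} obtained $\Oh(n)$. Planarity testing has a similar static history, and was later made dynamic with sublinear~\cite{GIS99} and then polylogarithmic~\cite{HR20} update time.

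Dynamic isomorphism has mostly been studied in parallel models. Etessami~\cite{Ete98} treated trees, and Mehta~\cite{Meh14} treated 3-connected planar graphs. Recently, Datta et al.~\cite{DKTVZ26} placed the problem for all planar graphs in DynFO, which means constant parallel time and polynomial work per update. As far as we know, the best sequential bound has remained $\Oh(n)$ per update, even for 3-connected graphs.

We take our lead from the dynamic strings of Lipt\'ak, Masillo, and Navarro~\cite{LMN24}, who develop a suggestion of Gawrychowski et al.~\cite{GKKLS18}. Most earlier solutions for strings work hard to cut equal strings in the same way. In~\cite{LMN24} the cuts are arbitrary, because a Karp-Rabin fingerprint~\cite{KR87} does not depend on how it is put together. Each part also stores fingerprints for the transformations that may later be applied to it. This suits planar graphs well, since it is unclear how to cut a large featureless grid consistently. We cut the graph arbitrarily, and let each piece store fingerprints for the ways in which a canonical traversal may later cross it.

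\subparagraph*{Our contribution.}
We show that the problem admits truly sublinear update time.

\begin{theorem}\label{thm:main}
A simple planar graph on $n$ vertices, initially without edges, can be maintained under edge deletions and planarity-preserving edge insertions in $\tO(n^{1-1/369})\subseteq\Oh(n^{0.998})$ expected amortized time per update, so that isomorphism of any two connected components is decided in $\Oh(1)$ time, correctly whp.
\end{theorem}

There are three obstacles. First, a traversal can cross a piece in exponentially many ways. We show that each crossing consists of few substrings of polynomially many strings, using Voronoi diagrams in planar graphs~\cite{Cab19,GKMSW21}. Second, the traversal needs a root, and we cannot try them all. We show that either some small neighborhood is rare or the graph is highly symmetric, and we narrow a rare set down to one orbit with $\Oh(\log n)$ traversals. Third, one update can create or destroy linearly many separation pairs. We show that the decomposition into 3-connected parts can also be assembled from few preprocessed trees.

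We have not optimized the exponent. Our space is polynomial rather than linear, and we do not reach the polylogarithmic times known for strings.

\subparagraph*{Operations supported.}
The update times below are expected and amortized.
\begin{itemize}
\item $\texttt{insert}(u,v)$ and $\texttt{delete}(u,v)$ add and remove the edge $uv$, in $\Oh(n^{0.998})$ time.
\item $\texttt{isomorphic}(u,v)$ tells whether the components of $u$ and $v$ are isomorphic as abstract unrooted graphs, in $\Oh(1)$ time.
\item $\texttt{equal}()$ applies when the graph is the disjoint union of two graphs on fixed vertex sets, connected or not. It tells whether they are isomorphic, in $\Oh(1)$ time.
\end{itemize}

\section{Basic concepts}\label{sec:basics}

The notation $\tO$ hides factors polylogarithmic in $n$, and ``whp'' means with probability at least $1-n^{-c}$ for any chosen constant $c$. We use the parameters
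\[ t=\lceil n^{1/369}\rceil,\qquad s=t^5,\qquad r=t^{92}. \]
A {\em dart} is an edge with a direction. Our intermediate graphs have labels on vertices and darts, and isomorphisms must preserve them. We write $|H|$ for the number of edges of $H$.

\subparagraph*{Flag graphs.}
A {\em flag} of a connected plane graph $K$ is a dart together with one of its two sides. The {\em flag graph} $\Gamma$ of $K$ joins each flag to three others. Color 0 leads to the other end of the edge on the same side. Color 1 leads across the corner to the adjacent dart at the same vertex. Color 2 leads to the other side of the dart. We call the directed edges of $\Gamma$ {\em arcs}. For a word $w$ of colors, $v\cdot w$ is the flag reached from $v$ by following $w$. The map $v\mapsto v\cdot w$ is a permutation.

The graph $\Gamma$ is connected, cubic, and plane, and the clockwise order of the colors is opposite at adjacent flags. Its faces are its two-colored cycles, one for each vertex, edge, and face of $K$. A flag takes the label of its dart. A face of $\Gamma$ takes the label of the vertex it stands for, if any. The {\em tag} of a face is its length and its label.

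Isomorphisms of flag graphs preserve colors and labels, so they are determined by the image of one flag. In particular, all orbits of the automorphism group have the same size. By Whitney's theorem~\cite{Whi32}, two 3-connected planar graphs are isomorphic iff their flag graphs are. The same holds for cycles.

\subparagraph*{Divisions and distances.}
For $\rho\le N$, the edges of an $N$-vertex simple planar graph can be divided in $\tO(N)$ time into $\Oh(N/\rho)$ {\em pieces} with $\Oh(\rho)$ vertices each. Every piece has $\Oh(\sqrt\rho)$ {\em boundary} vertices, which include all those it shares with other pieces~\cite{Fre87,KMS13}. A smaller graph is a single piece. We use the following form of the Fakcharoenphol-Rao implementation of Dijkstra's algorithm.

\begin{lemma}[\cite{FR06,KMS13}]\label{lem:fr}
Such a division can be chosen and preprocessed in $\tO(N)$ time so that the following holds. Let a graph consist of pieces, possibly from several divisions, and of $M$ further edges. Suppose that each piece meets the rest of the graph, and a given set of sources, only in its boundary. Then the distances from the set of sources to all boundary vertices and all endpoints of further edges can be found in $\tO(M+b)$ time, where $b$ is the total boundary size.
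\end{lemma}

\subparagraph*{Decomposition trees.}
For a connected graph $H$, let $\T_1(H)$ be the incidence tree of its vertices and its blocks. The vertex nodes are its {\em hubs}.

A 2-connected multigraph $H$ is {\em split} by partitioning its edges into two sets that share exactly two vertices $u,v$, and adding a {\em virtual edge} $uv$ to both. Split until every part is a cycle, a {\em bond} (two vertices joined by parallel edges), or a simple 3-connected graph. Then undo the splits that created two-edge parts, and those between two cycles or two bonds. The resulting {\em Tutte tree} does not depend on the choices made, has total size $\Oh(|H|)$, and is computable in linear time~\cite{HT73b,CE80}. The nodes that contain a given vertex form a subtree. Every pair of vertices whose removal disconnects $H$ is a virtual edge or a nonadjacent pair in a cycle node.

We obtain $\T_2(H)$ from the Tutte tree by inserting a two-edge bond between any two adjacent nodes that are not bonds. Its hubs are the bonds. In both $\T_1$ and $\T_2$, every tree edge has exactly one hub end. The graph at a node is its {\em torso}. Each tree edge appears in its two torsos as a {\em port}, which is a vertex in $\T_1$ and a virtual edge in $\T_2$.

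\subparagraph*{Dynamic embeddings.}
Holm and Rotenberg~\cite{HR20} maintain a plane embedding under our updates in $\Oh(\log^3 n)$ amortized time. Apart from adding or removing the edge, they change the embedding only by {\em flips}, so there are $\tO(1)$ amortized flips per update. A flip takes a subgraph that meets the rest in one or two {\em pivot} vertices, detaches it by cutting $\Oh(1)$ corners, and reattaches it, possibly mirrored.

We also need the clockwise order of three given darts at a vertex. Maintain a spanning forest~\cite{HLT01}, and for each tree the string of flags met when walking around it. The darts at a vertex appear in this string in their cyclic order. An update, a replacement of a tree edge, or a flip cuts the strings at $\Oh(1)$ places and rejoins the parts, reversing those that were mirrored. The splay trees of~\cite{LMN24} support these operations and yield the position of a symbol, so an order query takes $\tO(1)$ amortized time.

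\subparagraph*{Fingerprints and names.}
Fix a prime $p$ and two independent random bases $\beta,\gamma$ modulo $p$. A string $z$ has fingerprint $\kappa_\beta(z)=\sum_i z[i]\beta^{|z|-i}\bmod p$, so
\begin{equation}\label{eq:kr}
\kappa_\beta(zz')=\kappa_\beta(z)\,\beta^{|z'|}+\kappa_\beta(z').
\end{equation}
Colors are encoded as $1,2,3$. A multiset $M$ has fingerprint $\sum_{z\in M}\gamma^z$. For every object we compare, the fingerprint is a polynomial in $\beta,\gamma$ of degree $n^{\Oh(1)}$, and different objects of the same kind and length give different polynomials.

A dictionary assigns serial numbers, called {\em names}, to triples (kind, length, fingerprint) in order of first appearance. Labels are names, and our algorithms inspect fingerprints only through their names. Until the first collision, they thus behave as if the dictionary were keyed by the objects themselves, and that execution is independent of $\beta$ and $\gamma$. We use each dictionary for polynomially many steps. By the Schwartz-Zippel lemma and a union bound, there is no collision whp for a large enough $p=n^{\Oh(1)}$. We ignore collisions from now on. To {\em name} a graph is to compute a name that two graphs share iff they are isomorphic.

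\section{Our data structure for flag graphs}\label{sec:flags}

In this section we name a flag graph that is given as a small modification of preprocessed ones.

\subsection{The data structure}

We keep a collection of {\em stored} flag graphs, each preprocessed on its own. The input $\Gamma$ has $N$ flags. It is obtained from a disjoint union of stored graphs by changing some edges and labels. We call {\em dirty} the endpoints of changed edges, the relabeled flags, one flag of each relabeled face, and one flag of each stored graph used. Let $B$ be the number of dirty flags.

\begin{theorem}\label{thm:flags}
After preprocessing each stored graph in $\tO(t^{96})$ time per flag, we can name $\Gamma$ whp in $\tO(N/t+Bt^{45})$ expected time. The name does not depend on how $\Gamma$ is assembled.
\end{theorem}

We store each face as an array. The changed edges cut these arrays into $\Oh(B)$ intervals, which we follow to obtain the new faces. After $\tO(B)$ time, we can then find the tag of any face at a given flag in $\tO(1)$ time. Further tables are described where they are used.

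\subsection{Canonical tours}

Let $X$ be a nonempty set of flags, and let $D(v)$ be the distance from $v$ to $X$. The {\em address} $a(v)$ is the lexicographically least word of length $D(v)$ that leads from $v$ into $X$. Its first letter leads to the {\em parent} of $v$, and the rest is the address of the parent. This defines a spanning forest with one tree for each $x\in X$.

Order the arcs leaving $v$ cyclically as $0,1,2$ if $D(v)$ is even, and as $2,1,0$ otherwise. On each tree, this is the embedding of $\Gamma$ or its mirror image. Walk around the tree of $x$ in this order, starting with the arc of color 0 at $x$, traversing forest arcs and passing by the others. Every arc whose tail lies in the tree is met once. For the arc of color $i$ at $v$, write the record
\[ \bigl(\,i,\ \text{label of }v,\ a(v),\ a(v\cdot i),\ \text{tag of the face just before the arc at }v\,\bigr). \]
The resulting string is the {\em tour} of $x$. We fingerprint it with base $\gamma$, after replacing each address by its fingerprint in base $\beta$. Let $\tau_X(x)$ be its name. Tours are preserved by isomorphisms that preserve $X$. If $X=\{x\}$, addresses identify flags, so the tour determines $\Gamma$.

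To interpret tours for larger $X$, we use that the sphere is simply connected. A partition of the flags is {\em stable} if flags of a class have equal labels and each color maps classes into classes. A face is {\em regular} if, for every flag $v$ on it and every $v'$ in the class of $v$, the face with the same two colors at $v'$ has the same tag.

\begin{lemma}\label{lem:lift}
Let a stable partition have at most two irregular faces, and let $x,y$ be in the same class. If there are two irregular faces, suppose that $x$ and $y$ lie on the same one. Then an automorphism maps $x$ to $y$.
\end{lemma}
\begin{proof}
Fix a spanning tree of $\Gamma$ rooted at $x$, and set $\varphi(x\cdot w)=y\cdot w$ for the word $w$ of each root path. Then $\varphi$ preserves classes. Call the edge of color $i$ at $v$ {\em bad} if $\varphi(v\cdot i)\ne\varphi(v)\cdot i$. Tree edges are not bad, so the duals of the bad edges form a forest. If this forest has an edge, it has two leaves, that is, two faces with exactly one bad edge each.

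Let $C$ be such a face. Its other edges form a path, which $\varphi$ maps along a face $C'$ with the same colors. If $|C'|=|C|$, the remaining edge is not bad either. So $C$ is irregular. It is also not the irregular face through $x$ and $y$, for which $C'=C$. This leaves at most one leaf, so no edge is bad.

Thus $\varphi$ commutes with all colors, and it is a bijection because $\Gamma$ is connected. It preserves flag labels and the tags of regular faces. It permutes the irregular faces, and it fixes each of them, as there is at most one besides the one through $x$ and $y$.
\end{proof}

\begin{lemma}\label{lem:orbit}
If $\tau_X$ is constant on $X$, then $X$ is contained in one orbit.
\end{lemma}
\begin{proof}
A tree has at most one flag with a given address. Since all tours are equal, the address of a flag determines its label, its three tags, and the addresses of its neighbors. The partition by addresses is therefore stable, all its faces are regular, and $X$ is a class. Apply Lemma~\ref{lem:lift}.
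\end{proof}

\subsection{Computing the tours}

Divide each stored graph into pieces with a parameter $\rho$, as in Lemma~\ref{lem:fr}. A piece is {\em clean} if it contains no dirty flag and no flag of $X$. We call {\em explicit} the boundary flags and all flags of the other pieces. There are $\Oh(N/\sqrt\rho+(B+|X|)\rho)$ of them, and Lemma~\ref{lem:fr} gives $D$ on them in time nearly linear in their number.

\subparagraph*{Cells.}
Let $\Pi$ be a connected component of a clean piece minus its boundary. An {\em exit} is an arc that leaves $\Pi$. There are $b=\Oh(\sqrt\rho)$ exits. For an exit $e$, let $D_e$ and $a_e$ be the distance and the address of its head. For $v\in\Pi$, let $w_e(v)$ be the lexicographically least among the shortest words that lead from $v$ within $\Pi$ and then through $e$. These paths form a spanning tree $T_e$ of $\Pi$, rooted at the tail of $e$ and known at preprocessing.

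The flag $v$ ranks the exits by $|w_e(v)|+D_e$, breaking ties by the lexicographic order of $w_e(v)$. For a set $S$ of exits, the {\em $S$-owner} of $v$ is its best exit in $S$. The {\em $S$-cell} of $e$ is the set of flags that $e$ owns. We omit $S$ when it is the set of all exits. No word $w_e(v)$ is a prefix of another $w_{e'}(v)$, so
\begin{equation}\label{eq:addr}
a(v)=w_e(v)\,a_e\qquad\text{for the owner $e$ of $v$.}
\end{equation}
If the parent of $v$ in $T_e$ prefers $e'$ to $e$, then so does $v$, as we see by prepending one letter to both words. Every nonempty $S$-cell is therefore a subtree of $T_e$ that contains the root.

Since $\Pi$ is connected, $|D_e-D_{e'}|=\Oh(\rho)$. We can thus tabulate all cells for $|S|\le3$, for all values of these differences. The next lemma reduces larger sets to this case.

\subparagraph*{Runs.}
Let $L_e$ list the arcs with tail in $\Pi$ in the order of the walk around $T_e$. The direction of the walk depends on the parity of $D_e$, and we prepare both. The walk around the $S$-cell of $e$ is the subsequence of arcs whose tails $e$ owns. We call these arcs {\em retained}.

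The {\em ray} of an arc is the path of $T_e$ from the root to its tail, followed by its head if this lies in $\Pi$. Its {\em blocker} is the $S$-owner of the first flag on the ray that $e$ does not own, if there is such a flag. A {\em run} $(e,e',I)$ consists of an interval $I$ of $L_e$ and an exit $e'\in S$ such that every arc of $I$ has blocker $e'$ or no blocker. We allow $e'=e$.

\begin{lemma}\label{lem:runs}
Let $e\in S$.
\begin{enumerate}
\item On a run $(e,e',I)$, the retained arcs and the owners of their heads are the same for $S$ as for $\{e,e'\}$.
\item If the $S$-cell of $e$ is adjacent to $d$ other $S$-cells, then $L_e$ can be partitioned into $\Oh(d+1)$ runs, and we can find them in $\tO(|S|)$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
A flag whose $S$-owner is $e$ or $e'$ has the same $\{e,e'\}$-owner. So the ray of an arc in $I$ leaves the cell of $e$ at the same flag in both cases, or in neither. This gives the first claim.

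The arcs whose rays leave the cell through the same arc are consecutive in $L_e$, and these groups follow the cyclic order around the cell. Cells are connected and disjoint. By planarity, the sequence of blockers has no subsequence $e',e'',e',e''$ with $e'\ne e''$. Such a sequence over $d$ symbols has at most $2d-1$ maximal blocks of equal symbols~\cite{SA95}. Arcs without a blocker can join any run, and an empty cell needs only one run.

To find the runs, write $S=S_1\cup S_2$ with two halves that both contain $e$, and recurse. Overlay the two partitions. On an interval where they name $e'$ and $e''$, the first flag of a ray that is lost within $S_1$ is the first one lost to $e'$, and $e'$ is its $S_1$-owner. The same holds for $S_2$ and $e''$. The blockers for $S$ are thus those for $\{e,e',e''\}$, whose $\Oh(1)$ runs are tabulated. We then absorb the intervals without any blocker, detected with tabulated prefix counts, and merge neighbors that name the same exit. This restores the bound on the number of runs, so each level of the recursion takes $\tO(|S|)$ time.
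\end{proof}

Applying Lemma~\ref{lem:runs} to all exits would take $\tO(b^2)$ time, as much as reading the piece. We first restrict the possible neighbors of each cell, by random sampling in the style of Clarkson and Shor~\cite{CS89}.

\begin{lemma}\label{lem:cells}
In $\tO(b^{3/2})$ expected time we can find the owner of the tail of each exit, and $\Oh(b)$ runs that partition the lists $L_e$ of all nonempty cells.
\end{lemma}
\begin{proof}
Let $R$ contain one fixed exit, and each other exit independently with probability $b^{-1/2}$. Compute the runs of all $R$-cells in $\tO(|R|^2)$ time. There are $\Oh(|R|)$ of them, since the adjacency graph of the cells is planar.

The {\em region} of a triple $(e,e',I)$ consists of the endpoints in $\Pi$ of the arcs of $I$ that are retained for $\{e,e'\}$. An exit {\em conflicts} with the triple if some flag of the region prefers it to both $e$ and $e'$. This involves three exits, so tabulated prefix counts decide it in constant time. We test every exit against every computed run. No exit of $R$ conflicts with such a run, by Lemma~\ref{lem:runs}(1). There are only $\rho^{\Oh(1)}$ triples. By a union bound, with probability $1-\rho^{-c}$ every computed run has $\Oh(\sqrt b\log\rho)$ conflicts, for any constant $c$.

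The {\em candidates} of a run are $e$, $e'$, and its conflicts. They include the true owner of every flag in its region. For the tail of each exit, we scan the runs to find a region that contains it, and then scan the candidates to find its owner.

Every edge of $\Pi$ lies in some region. So the exits of two adjacent cells are candidates of a common run. Let $S_e$ consist of $e$ and all exits that are candidates of a common run with it. Then $\sum_e|S_e|=\tO(b^{3/2})$ in expectation. If the cell of $e$ is nonempty, its true blockers own adjacent cells, so they are also its blockers for $S_e$. We finish by applying Lemma~\ref{lem:runs} to each such $S_e$.
\end{proof}

\subparagraph*{Putting the fingerprints together.}
We can now concatenate the tours from preprocessed strings.

\begin{lemma}\label{lem:tours}
After $\tO(\rho^4)$ preprocessing time per flag, all names $\tau_X(x)$, $x\in X$, can be computed in $\tO(N/\rho^{1/4}+(B+|X|)\rho)$ expected time.
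\end{lemma}
\begin{proof}
Lemma~\ref{lem:cells} costs $\tO(\rho^{3/4})$ on each of the $\Oh(N/\rho+B)$ clean pieces. It gives $D$ at the tails of exits, and hence the parents of all explicit flags. By increasing $D$, using \eqref{eq:kr} and \eqref{eq:addr}, we fingerprint the addresses of explicit flags and of tails of exits.

Cut the runs at the retained exits. The tours now consist of {\em segments}. A segment is a single arc with an explicit endpoint, or the retained arcs of a run with no retained exit. Each segment has a known successor, and the record of a single arc is known.

Consider a segment $(e,e',I)$ of the second kind. By Lemma~\ref{lem:runs}(1), its arcs and the owners of their endpoints depend only on $e,e',I$, the direction, and $D_e-D_{e'}$. Call a face {\em exposed} if it has an explicit flag. The other faces still have their stored tags. By \eqref{eq:kr} and \eqref{eq:addr}, the fingerprint of the segment is an affine function of
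\[ \beta^{D_e},\quad \kappa_\beta(a_e),\quad \beta^{D_{e'}},\quad \kappa_\beta(a_{e'}), \]
and of the tags of the exposed faces in its records. We tabulate its length and its coefficients. For the tags, we keep one coefficient for each maximal path of a face within $\Pi$ that the segment touches. There are $\Oh(b^2\rho^3)$ entries, each computed in $\tO(\rho)$ time. The tables for three exits take $\tO(b^3\rho^3)$ time. Both are $\tO(\rho^5)$ per piece.

It remains to bound the number of tag terms evaluated in $\Pi$. There are $\Oh(b)$ segments and $\Oh(b)$ maximal face paths. Draw the segments as disjoint curves close to their trees, and put a point for each face path inside its face. Each point can be joined, without crossings, to the segments that pass its corners. The incidence graph is thus planar, and has $\Oh(b)$ edges. We evaluate all segments and concatenate them with \eqref{eq:kr}.
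\end{proof}

\subsection{Finding few candidate roots}

Lemma~\ref{lem:tours} needs a small set $X$, which we must choose canonically. The {\em $i$-ball} of a flag is the subgraph induced by the flags within distance $i$ of it. Its {\em $i$-type} is the name of this rooted ball, with its colors, its flag labels, and the labels of the faces that lie entirely in it. A type is {\em rare} if it occurs at least once and at most $N/s$ times. Fewer than $s$ occurring types of a given radius are not rare. Let $h=201s$.

\begin{lemma}\label{lem:balls}
There is $k=\Theta(s^4)$ such that, for $i\le h$, every $i$-ball whose type is not rare has at most $k$ flags.
\end{lemma}
\begin{proof}
Suppose that such a ball has more than $k$ flags, and fix a word of length at most $h$ to each of them. By a division of $\Gamma$, we can mark $\Oh(N/\sqrt k)$ edges whose removal leaves components with at most $k/2$ flags. From each occurrence of the type, more than half of the words cross a marked edge. Hence some word does so from more than $N/(2s)$ flags. But each prefix of a word acts as a permutation, so a word crosses a marked edge from only $\Oh(hN/\sqrt k)$ flags. This is a contradiction when $k$ is a large enough multiple of $(sh)^2$.
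\end{proof}

\begin{lemma}\label{lem:rare}
In $\tO(N/s+Bs^9)$ time we can find the least radius $i\le h$ that has a rare type and list the flags of its least rare type, or find that there is no such radius.
\end{lemma}
\begin{proof}
At preprocessing we compute the types of all balls with radius at most $h$ and at most $4k$ flags, in $\tO(s^5)$ time per flag. Each stored graph keeps its flags grouped and sorted by type, for each radius.

We try $i=0,1,\ldots,h$. When we reach $i$, Lemma~\ref{lem:balls} applies to all $(i-1)$-balls, so all $i$-balls have at most $4k$ flags. Only the $\Oh(Bk)$ flags within distance $i$ of a dirty flag can differ from their stored types. We recompute those in $\tO(Bk^2)$ time and correct the lists temporarily. The least rare type, if any, is among the $s$ least occurring types. We find and count these by merging the lists, in $\tO(Bs)$ time. Over all radii, the time is $\tO(hBk^2)$ plus the output size.
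\end{proof}

If nothing is rare, the graph is very symmetric. The first step of the proof is that of the local criterion for regular point systems~\cite{DDSG76}.

\begin{lemma}\label{lem:sym}
If no type of radius at most $h$ is rare, then $\Gamma$ has at most $2s$ orbits.
\end{lemma}
\begin{proof}
The number of $i$-types is nondecreasing in $i$ and less than $s$. So it is the same for some $j$ and $j+1$ with $200s\le j<h$. The $j$-type of a flag then determines its $(j+1)$-type, and hence the $j$-types of its neighbors. The partition by $j$-types is thus stable. It has $q<s$ classes, all of size $N/q$.

Call a face {\em long} if its length exceeds $200s$. Every other face lies in the $j$-ball of each of its flags, so it is regular. The faces that stand for edges have length 4. The number $\ell$ of long faces is therefore at most $2N/(200s)$.

View the flags as the triangles of the barycentric subdivision of the sphere. Remove a small disk around the center of each long face, and identify the triangles of each class. The partition is stable and the remaining faces are regular, so this is an orbifold covering, of degree $N/q$, onto a compact connected 2-orbifold $O$. Hence $2-\ell=(N/q)\chi(O)$. By the Hurwitz-Siegel bound, such an orbifold with $\chi(O)<0$ has $\chi(O)\le-1/84$~\cite{Sie45,Thu80}. So $\ell\ge3$ would give $\ell>N/(84s)$, contradicting $\ell\le N/(100s)$.

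There are thus at most two irregular faces. If there are two, a class that meets them lies entirely on them, and at least half of it lies on the same one. In any case, Lemma~\ref{lem:lift} gives an orbit of size at least $N/(2s)$. All orbits have the same size.
\end{proof}

\subsection{Choosing the root}

\begin{proof}[Proof of Theorem~\ref{thm:flags}]
We prepare Lemma~\ref{lem:tours} for both $\rho=t^4$ and $\rho=t^{24}$. On input $\Gamma$, we first run Lemma~\ref{lem:rare}, which takes $\tO(N/t+Bt^{45})$ time.

Suppose that it returns a set $X$, so $|X|\le N/t^5$. We compute $\tau_X$ with $\rho=t^4$, in $\tO(N/t+Bt^4)$ time. If $\tau_X$ is not constant, we keep in $X$ only the flags with its least frequent value, breaking ties by name, and repeat. Each round at least halves $X$. Every step commutes with isomorphisms, so $X$ is always a union of orbits. By Lemma~\ref{lem:orbit} it ends as a single orbit. We return $\tau_{\{x\}}(x)$ for any $x\in X$.

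Otherwise, by Lemma~\ref{lem:sym}, $\Oh(s\log n)$ random flags hit every orbit whp. We return the least value of $\tau_{\{x\}}(x)$ among them. With $\rho=t^{24}$, this takes $\tO(s(N/t^6+Bt^{24}))$ time, which is within the bound.

In both cases isomorphic graphs receive the same name, and the name determines $\Gamma$.
\end{proof}

\section{Extension to all planar graphs}\label{sec:general}

A {\em fragment} is a connected planar graph with $\Oh(r)$ edges and some vertices designated as {\em terminals}. A {\em presentation} of $H$ writes it as a union of edge-disjoint preprocessed fragments that meet only in terminals. It may also override some labels. Its {\em weight} is the number of fragments, plus their total number of terminals, plus the number of overrides. Fragments of constant size can be preprocessed when needed, in $\tO(t^{45})$ time each.

The fragments we start from are subgraphs of the graph $G$ whose embedding is maintained as in Section~\ref{sec:basics}. We assume that no nonterminal vertex of a fragment has been a pivot since the fragment was preprocessed.

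\begin{theorem}\label{thm:general}
After preprocessing each fragment in $\tO(r^{5/2})$ expected time per edge, a component $H$ of $G$ with a presentation of weight $B$ can be named whp in $\tO(|H|/t+Bt^{45})$ expected time.
\end{theorem}

\subsection{Naming a decomposition tree}

We name connected graphs through $\T_1$, and their 2-connected blocks through $\T_2$. The procedure is the same for both trees.

A {\em cluster} is a subtree $C$ with at most two {\em outer} edges, that is, tree edges leaving it. A {\em frame} orders the outer edges and, in $\T_2$, directs their ports. In $\T_2$ we also erase, within $C$, the labels of the endpoints of those ports. An isomorphism of framed clusters is a tree isomorphism together with isomorphisms of the torsos that agree on ports and respect the frames.

Take the centroid of $C$. If there are two, they are adjacent, and we take the hub. The {\em splitting node} $\mu$ is this centroid, unless $C$ has two outer edges. In that case it is the node closest to the centroid on the path between them. The components of $C-\mu$ are clusters, and sizes halve within every two levels of this recursion.

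The name of a framed cluster is the name of the torso of $\mu$, with its ports labeled as follows. An outer port shows its position and direction in the frame. Any other port leads to a component $C'$ of $C-\mu$. We frame $C'$ with this port first, followed by the outer edge of $C$ that it contains, if any, with the direction it has in $C$. The port shows which outer edge that is, and the name of the framed $C'$. In $\T_2$, each of its two darts shows the name for the corresponding direction.

The choice of $\mu$ commutes with isomorphisms. By induction, framed clusters have equal names iff they are isomorphic. Since the decompositions are unique, the name of the whole tree is a name for the graph.

A hub of $\T_1$ is named by its label and the multiset of its port labels. A bond is named by the unordered pair, over the two orders of its vertices, of their labels and the multiset of the label pairs of its edges. Multiset fingerprints are additive, so these take time nearly linear in the weight. A block with one edge is named directly. Cycles and 3-connected torsos are named by Theorem~\ref{thm:flags}.

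\subparagraph*{Stored trees.}
From each fragment $F$ we will derive {\em stored trees} of torsos, of total size $\Oh(|F|)$. Each has some nodes, at least one, declared {\em open}. We say that a decomposition tree is {\em assembled with weight $B$} if:
\begin{itemize}
\item it arises from $\Oh(B)$ stored trees by merging groups of open nodes and adding $\Oh(B)$ tree edges between open nodes;
\item the torsos of the open nodes are presented by stored torsos and single edges, with total weight $\Oh(B)$;
\item only $\Oh(B)$ vertex labels differ from the stored ones.
\end{itemize}
For each relabeled vertex we also declare open one node that contains it (its hub, in $\T_1$). A cluster without open nodes is then exactly as stored. Indeed, in $\T_2$ a relabeled vertex can occur in it only as an endpoint of an outer port, where its label is erased.

At preprocessing we name all $\Oh(|F|^2)$ framed clusters without open nodes. Each takes $\tO(|F|t^{45})$ time by the definition, presenting all torsos by single edges. If the whole far side of a port has no open node, we store the resulting label on that port as its {\em default}. The stored torsos, with these labels, are the fragments of the next level, and we preprocess them in turn. As $t^{45}\le\sqrt r$ and $t^{96}\le r^{5/2}$, the total time is $\tO(|F|r^{5/2})$.

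\begin{lemma}\label{lem:tree}
Let the tree be assembled with weight $B$. In $\tO(B)$ time, naming it reduces to naming torsos of total size $\Oh(|H|)$, with presentations of total weight $\tO(B)$.
\end{lemma}
\begin{proof}
We recurse only into clusters that contain an open node, computing the names for all $\Oh(1)$ frames together, and look up the others. There are $\Oh(B)$ such clusters on each of $\Oh(\log n)$ levels. Each node is the splitting node of at most one cluster.

At a splitting node, a port keeps its default unless it leads to an outer edge or to a cluster with an open node. At most four vertex labels are erased there. Each relabeled vertex shows its label in only one splitting node, since it is erased in all later ones. So there are $\tO(B)$ overrides in total.

We keep the stored trees as top trees~\cite{AHLT05}. They support links, cuts, weighted centroids, and navigation along paths in $\Oh(\log n)$ time. A merged node is represented by linking its parts and giving them total weight one. This lets us find each splitting node, and distribute the open nodes among the components around it, in $\tO(1)$ time per open node. We undo the changes afterwards.
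\end{proof}

It remains to assemble the two trees. In both cases we decompose a small substitute graph, in the spirit of the compressed certificates of Galil et al.~\cite{GIS99}.

\subsection{Cut vertices}

\begin{lemma}\label{lem:blocks}
Given a presentation of weight $B$ of a connected graph $H$, we can assemble $\T_1(H)$ with weight $\Oh(B)$ in $\tO(B)$ time. Each stored block torso is a block of a fragment or has exactly two terminals.
\end{lemma}
\begin{proof}
Let $F$ be a fragment with terminal set $Z$, which we may assume nonempty. Let $\St$ be the least subtree of $\T_1(F)$ that contains $Z$. Blocks outside $\St$ are blocks of $H$. Let $Z^*$ consist of $Z$, the hubs of degree at least three in $\St$, and the neighbors in $\St$ of blocks of degree at least three in $\St$. Cutting $\St$ at $Z^*$ leaves $\Oh(|Z|)$ {\em links}, with $\Oh(|Z|)$ incidences to $Z^*$ in total. A link is a single block, or a path of blocks between two vertices of $Z^*$.

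For each link we store two trees: the link as it is, and the link with its blocks merged into one node. Both include the subtrees hanging from it. For each vertex of $Z^*$ we store its hub with its hanging subtrees. These hubs and the link nodes adjacent to them are open. The terminals of a link are its vertices in $Z^*$.

Form a multigraph $\hat H$ of size $\Oh(B)$ by replacing each link by a cycle through its terminals, or by an edge if it has two. If this edge is a bridge of $\hat H$, the blocks of the link are blocks of $H$, and we use its first tree. For any other block of $\hat H$, the union of its links is one block of $H$, and we merge their second trees. Finally we merge the hubs of equal vertices and join them to their blocks.
\end{proof}

\subsection{Separation pairs}

\begin{lemma}\label{lem:pairs}
Let a 2-connected graph $H$ be presented with weight $B$ by fragments as in Lemma~\ref{lem:blocks}. Then we can assemble $\T_2(H)$ with weight $\Oh(B)$ in $\tO(B)$ time.
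\end{lemma}
\begin{proof}
If $H$ is a single fragment, we use its whole tree, stored with an arbitrary open node. Otherwise every fragment has at least two terminals.

{\em Reducing the fragments.} Let $F$ have terminal set $Z$. Whenever a set of at least two edges of $F$ meets the other edges of $F$ and the terminals in only two vertices, we split it off and leave a virtual edge. These are also splits of $H$. We decompose the split-off parts at preprocessing, and they hang from the edges of the reduced fragment $F'$. If $|Z|=2$, then $F'$ is a single edge. Otherwise it is simple, planar, and 2-connected, and its vertices of degree two are terminals. Let $H'$ be the union of the reduced fragments.

{\em Tubes.} For $|Z|\ge3$, consider the Tutte tree of $F'$, treating all edges of $F'$ as real. Mark, for each terminal, one node that contains it. All leaves are then marked, because $F'$ is reduced. Mark also the nodes of degree at least three. The unmarked nodes form $\Oh(|Z|)$ paths. A terminal occurring in such a path lies on one of its two end virtual edges, so there are at most four. For each of them, mark the first and the last node of the path that contain it.

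We call the remaining paths {\em tubes}. By construction, every terminal that occurs in a tube lies on both of its end virtual edges. Let $Z^*$ consist of the terminals and the endpoints of the virtual edges of marked nodes, over all fragments. Then $|Z^*|=\Oh(B)$. This set contains all vertices of marked cycles, and it meets a tube exactly in its end virtual edges.

{\em The substitute graph.} Each component of $H'-Z^*$ lies in one reduced fragment, and so has at least three neighbors. Form $\hat H$ by replacing each such component with three new vertices adjacent to all its neighbors. We keep the edges between vertices of $Z^*$, and call them {\em direct}. As each $F'$ is simple and planar, $\hat H$ has size $\Oh(B)$. It is 2-connected, but need not be planar.

Compute the Tutte tree of $\hat H$. No new vertex is in a separation pair, and each inserted graph $K_{3,d}$, $d\ge3$, lies in one 3-connected torso. Restoring the components therefore gives a decomposition of $H'$ by splits. Its cycles and bonds are unchanged. Let $\hat K$ be a 3-connected torso, and let $K$ be the graph it becomes.

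{\em We claim that $K$ is 3-connected, or all its vertices lie in one tube.} Suppose that $\{x,y\}$ separates $K$, and hence $H'$. It is not contained in $Z^*$, since it would then separate $\hat K$. Say that $x\notin Z^*$ lies in $F'$. Every component of $H'-\{x,y\}$ contains a neighbor of $x$, and these neighbors are all in $F'$. As $F'-x$ is connected, $y$ is in $F'$ too, and $\{x,y\}$ separates $F'$.

Since $x\notin Z^*$, this pair is a virtual edge inside a tube $U$, or a nonadjacent pair in a cycle of $U$. Such a cycle has two virtual edges, which cover all its vertices. So it has length four, and $x,y$ are opposite. In both cases the pair cuts $U$, and with it $F'$, into a left and a right side.

Each side is connected after removing $x$ and $y$. For a virtual edge, this holds whenever the adjacent node on that side is not a bond. A bond of $U$ adds only the edge $xy$, and its neighbors are not bonds. For a four-cycle, each side minus $\{x,y\}$ is the graph behind a virtual edge with one endpoint removed, which is connected. It follows that the two sides lie in different components of $H'-\{x,y\}$.

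Let $W$ and $W'$ be the endpoint sets of the left and right end virtual edges of $U$. Suppose that a component of $H'-V(U)$ has neighbors $u\in W\setminus W'$ and $u'\in W'\setminus W$. Neither is a terminal. So all edges at $u$ outside $U$ are on the left side of $F'$, and all those at $u'$ are on the right side. The component then joins the two sides and avoids $x,y$, a contradiction. Hence each component of $H'-V(U)$ has its neighbors within $W$ or within $W'$. These pairs lie in $Z^*$, so in $\hat H$ they separate that component from the new vertices that replaced $x$. As $\hat K$ is 3-connected, it contains no vertex of that component. This proves the claim.

{\em Assembly.} For each component of $F'-Z^*$ we store an open node. Its torso is the component with its edges to $Z^*$, and it carries the trees that hang from those edges. A 3-connected $K$ that is not inside a tube is a union of such torsos and of direct and virtual edges.

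A tube has at most four vertices of $Z^*$ and, by planarity, $\Oh(1)$ components. A graph $K$ inside it consists of some of these components and some edges on those vertices. We store the decompositions of all $\Oh(1)$ such 2-connected graphs, with their hanging trees. The nodes that contain an edge between vertices of $Z^*$, other than the virtual edges of this decomposition, are open. Finally, we store the tree that hangs from each direct edge, with an open root.

Together these decompose $H$ into cycles, bonds, and 3-connected graphs, and only $\Oh(B)$ of the splits are not internal to a stored tree. At those splits we remove two-edge parts, merge adjacent cycles and adjacent bonds, and insert the required hubs. To allow this, open cycles and bonds are stored without the edges at which they may be merged, so that a merged torso is a union of stored paths or of stored bundles of edges. The result is $\T_2(H)$, by the uniqueness of the Tutte tree.
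\end{proof}

\subsection{From torsos to flag graphs}

\begin{lemma}\label{lem:embed}
Let $K$ be a cycle or a 3-connected torso, presented with weight $B$ as in Lemma~\ref{lem:pairs}. In $\tO(B)$ amortized time we can obtain its flag graph from stored ones with $\Oh(B)$ dirty flags.
\end{lemma}
\begin{proof}
This is immediate for a union of paths that forms a cycle, and for a torso that is stored whole. Otherwise $K$ is 3-connected. Each of its fragments is a single edge, or a connected set of nonterminal vertices with their incident edges.

Each edge $uv$ of $K$ stands for a part of a block of $G$. Represent its dart at $u$ by any dart of this part at $u$. The part minus $u$ is connected, and so is the block minus the vertices of the part. By planarity, the darts of the part at $u$ are consecutive among those of the block. So the representatives appear in the order of the embedding that $G$ induces on $K$. They are stored for the edges of reduced fragments, and a traversal of the Tutte tree of $\hat H$ provides them for its virtual edges.

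For each fragment $A$ of $K$, we store the flag graph of the embedding induced by $G$ at preprocessing time. Unless $A$ is a single edge, it has a subdivision in $G$ that is connected without its terminals, and none of its other vertices has been a pivot. Each flip has therefore kept or mirrored its embedding as a whole. One order query at a nonterminal vertex gives its present orientation.

It remains to interleave the cyclic dart lists of the fragments at each terminal $u$. Two fragments cannot alternate as $A,A',A,A'$ around $u$, since a cycle through $u$ and the nonterminals of $A$ would separate the nonterminals of $A'$. So $d$ fragments at $u$ form $\Oh(d)$ maximal blocks of darts. We find these with a heap and binary searches, using $\tO(d)$ order queries. Only the edges of color 1 between consecutive blocks change.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Lemmas~\ref{lem:blocks} and~\ref{lem:tree} reduce the task to naming blocks. Lemmas~\ref{lem:pairs} and~\ref{lem:tree} reduce that to naming bonds, cycles, and 3-connected graphs. Lemma~\ref{lem:embed} and Theorem~\ref{thm:flags} handle the last two kinds. At each level the total size is $\Oh(|H|)$ and the total weight is $\tO(B)$.
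\end{proof}

\section{Updates and queries}\label{sec:updates}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We maintain the embedding throughout, and work in phases. At the start of a phase we draw new bases, empty the dictionary, and compute a division of $G$ with parameter $r$. The connected components of its pieces are our fragments, and the shared vertices are their terminals. We preprocess them in $\tO(nr^{5/2})$ total time. A fragment without terminals is a component of $G$, and we store its name. Isolated vertices have a fixed name. The other fragments have total weight $\Oh(n/\sqrt r)$.

To {\em dissolve} a fragment is to replace it by its single edges, with all their endpoints as terminals. This adds $\Oh(r)$ to the weight. We dissolve a fragment when one of its edges is deleted, and when one of its nonterminal vertices becomes a pivot or an endpoint of a new edge. A new edge is a fragment by itself. Each update or flip thus dissolves at most two fragments, and the assumption of Section~\ref{sec:general} always holds.

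A phase ends with the update that brings the number of updates and flips in it to at least $n/r^{3/2}$. Within a phase, the weight stays $B=\Oh(n/\sqrt r)=\Oh(n/t^{46})$. The first phase has no edges to preprocess. Charging each later preprocessing to the previous phase costs $\tO(r^4)=\tO(t^{368})$ per update or flip. This also covers the preprocessing of the single edges.

After each update, we group the fragments that have terminals into connected components, in $\Oh(B)$ time. We name all these components with Theorem~\ref{thm:general}, in $\tO(n/t+Bt^{45})=\tO(n/t)$ expected time. There are $\tO(1)$ amortized flips per update, so the expected amortized update time is
\[ \tO(n/t+t^{368})=\tO(n^{1-1/369}). \]

We write the name of each component on its terminals and fragments. Every nonterminal vertex points to its fragment, so \texttt{isomorphic} compares two names in constant time. For \texttt{equal}, we count the components with each name in each of the two graphs, and keep the number of names whose counts differ. An update within a phase changes $\Oh(B)$ counts.
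\end{proof}

Correct answers depend only on the graph. The guarantees therefore also hold when updates are chosen according to earlier answers.

\section{Conclusion}\label{sec:conclusion}

We have shown that isomorphism of planar graphs can be maintained under edge updates polynomially faster than it can be recomputed. As for dynamic strings~\cite{LMN24}, isomorphic objects need not be decomposed alike. It suffices that a canonical string can be put together from the stored pieces, whatever they are.

Our saving in the exponent is small. Most of the loss comes from the search for a rare type and from the tables of cluster names, both of which use brute force. Our method visits every boundary vertex of a division after each update, so it cannot go below $\sqrt n$ time. Whether polylogarithmic update time is possible remains open, and so does a deterministic sublinear solution.

\begin{thebibliography}{99}

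\bibitem{AHLT05} S.~Alstrup, J.~Holm, K.~de Lichtenberg, and M.~Thorup. Maintaining information in fully dynamic trees with top trees. {\em ACM Trans. Algorithms}, 1(2), 2005.

\bibitem{Cab19} S.~Cabello. Subquadratic algorithms for the diameter and the sum of pairwise distances in planar graphs. {\em ACM Trans. Algorithms}, 15(2), 2019.

\bibitem{CK22} P.~Charalampopoulos and A.~Karczmarz. Single-source shortest paths and strong connectivity in dynamic planar graphs. {\em J. Comput. Syst. Sci.}, 124, 2022.

\bibitem{CS89} K.~L. Clarkson and P.~W. Shor. Applications of random sampling in computational geometry, II. {\em Discrete Comput. Geom.}, 4, 1989.

\bibitem{CE80} W.~H. Cunningham and J.~Edmonds. A combinatorial decomposition theory. {\em Canad. J. Math.}, 32(3), 1980.

\bibitem{DKTVZ26} S.~Datta, A.~Khan, F.~Tschirbs, N.~Vortmeier, and T.~Zeume. Dynamic planar graph isomorphism is in DynFO. arXiv:2604.22365, 2026.

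\bibitem{DDSG76} B.~N. Delone, N.~P. Dolbilin, M.~I. Shtogrin, and R.~V. Galiulin. A local criterion for regularity of a system of points. {\em Soviet Math. Dokl.}, 17, 1976.

\bibitem{Ete98} K.~Etessami. Dynamic tree isomorphism via first-order updates. In {\em PODS}, 1998.

\bibitem{FR06} J.~Fakcharoenphol and S.~Rao. Planar graphs, negative weight edges, shortest paths, and near linear time. {\em J. Comput. Syst. Sci.}, 72(5), 2006.

\bibitem{Fre87} G.~N. Frederickson. Fast algorithms for shortest paths in planar graphs, with applications. {\em SIAM J. Comput.}, 16(6), 1987.

\bibitem{GIS99} Z.~Galil, G.~F. Italiano, and N.~Sarnak. Fully dynamic planarity testing with applications. {\em J. ACM}, 46(1), 1999.

\bibitem{GKMSW21} P.~Gawrychowski, H.~Kaplan, S.~Mozes, M.~Sharir, and O.~Weimann. Voronoi diagrams on planar graphs, and computing the diameter in deterministic $\tilde O(n^{5/3})$ time. {\em SIAM J. Comput.}, 50(2), 2021.

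\bibitem{GKKLS18} P.~Gawrychowski, A.~Karczmarz, T.~Kociumaka, J.~{\L}\k{a}cki, and P.~Sankowski. Optimal dynamic strings. In {\em SODA}, 2018.

\bibitem{HLT01} J.~Holm, K.~de Lichtenberg, and M.~Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. {\em J. ACM}, 48(4), 2001.

\bibitem{HR20} J.~Holm and E.~Rotenberg. Fully-dynamic planarity testing in polylogarithmic time. In {\em STOC}, 2020.

\bibitem{HT73a} J.~E. Hopcroft and R.~E. Tarjan. A $V\log V$ algorithm for isomorphism of triconnected planar graphs. {\em J. Comput. Syst. Sci.}, 7(3), 1973.

\bibitem{HT73b} J.~E. Hopcroft and R.~E. Tarjan. Dividing a graph into triconnected components. {\em SIAM J. Comput.}, 2(3), 1973.

\bibitem{HW74} J.~E. Hopcroft and J.~K. Wong. Linear time algorithm for isomorphism of planar graphs. In {\em STOC}, 1974.

\bibitem{KR87} R.~M. Karp and M.~O. Rabin. Efficient randomized pattern-matching algorithms. {\em IBM J. Res. Dev.}, 31(2), 1987.

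\bibitem{KR16} H.~Kim and G.~Rote. Congruence testing of point sets in 4-space. In {\em SoCG}, 2016.

\bibitem{KMS13} P.~N. Klein, S.~Mozes, and C.~Sommer. Structured recursive separator decompositions for planar graphs in linear time. In {\em STOC}, 2013.

\bibitem{LMN24} Zs.~Lipt\'ak, F.~Masillo, and G.~Navarro. A textbook solution for dynamic strings. arXiv preprint, March 2024.

\bibitem{Meh14} J.~C. Mehta. Dynamic complexity of planar 3-connected graph isomorphism. In {\em CSR}, 2014.

\bibitem{SA95} M.~Sharir and P.~K. Agarwal. {\em Davenport-Schinzel Sequences and Their Geometric Applications}. Cambridge University Press, 1995.

\bibitem{Sie45} C.~L. Siegel. Some remarks on discontinuous groups. {\em Ann. of Math.}, 46, 1945.

\bibitem{Thu80} W.~P. Thurston. {\em The Geometry and Topology of Three-Manifolds}, Chapter 13. Princeton lecture notes, 1980.

\bibitem{Wei66} L.~Weinberg. A simple and efficient algorithm for determining isomorphism of planar triply connected graphs. {\em IEEE Trans. Circuit Theory}, 13(2), 1966.

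\bibitem{Whi32} H.~Whitney. Congruent graphs and the connectivity of graphs. {\em Amer. J. Math.}, 54(1), 1932.

\end{thebibliography}

\appendix

\section{Other Related Work}

Our cells are additively weighted Voronoi cells. Cabello~\cite{Cab19} introduced the method of preprocessing a piece for all weights of a few sites, and then aggregating over the cells of a full diagram. Gawrychowski et al.~\cite{GKMSW21} made it faster and deterministic, and Charalampopoulos and Karczmarz~\cite{CK22} applied it to dynamic shortest paths. Those works are free to break ties between shortest paths arbitrarily, whereas ours must be broken canonically. This is why we prove Lemmas~\ref{lem:runs} and~\ref{lem:cells} directly, with a weaker time bound. The merging in Lemma~\ref{lem:runs} is the usual divide and conquer for lower envelopes~\cite{SA95}.

Keeping the smallest class of candidates until they all look alike is a standard device in congruence testing. Kim and Rote~\cite{KR16} prune by the shapes of Voronoi cells on a flat torus, much as we prune by tours. Clusters with two outer edges are borrowed from top trees~\cite{AHLT05}.

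\end{document}
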